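\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cL}{\mathcal{L}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\re}{Re}

\title{\bf Birkhoff standard form and apparent singularities of twisted connections: The meromorphic reduction problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
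\maketitle

\begin{abstract}
In this paper, we settle Birkhoff's reduction problem. It asks whether a linear differential system of size $n$, with a singularity of Poincar\'e rank $r\geq1$ at infinity, is always meromorphically equivalent to a polynomial system of rank at most $r$. We show that the answer is negative and we give explicit counterexamples, starting with $n=r=4$. More precisely, the reduction is always possible if and only if $n\leq3$, or $n=4$ and $r\leq3$, or $n=5$ and $r=1$. We also prove that the unavoidable increase of the rank can be proportional to $r$, already for $n=4$. The obstruction comes from counting the apparent singularities of a connection with a ramified pole.
\end{abstract}

\tableofcontents

\section{Introduction and summary of the results}

Let $\theta=z\frac{d}{dz}$ and consider a system $\theta Y=A(z)Y$ of size $n$, where $A$ has a pole of order $r$ at infinity. The integer $r$ is the Poincar\'e rank. In 1913, Birkhoff \cite{Birkhoff} asserted that a gauge transformation holomorphic at infinity always turns $A$ into a polynomial of degree $r$, now called a Birkhoff standard form. His argument is valid for diagonalizable monodromy, but Gantmacher \cite{Gantmacher} and Masani \cite{Masani} found counterexamples of size two. These disappear when the gauge transformation is allowed a pole at infinity. Birkhoff's reduction problem asks whether such a meromorphic transformation always produces a standard form without increasing the Poincar\'e rank. We refer to \cite{BalserSurvey} for a survey.

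A positive answer was obtained by Turrittin \cite{Turrittin} when the leading coefficient has distinct eigenvalues, by Jurkat, Lutz and Peyerimhoff \cite{JLP} for $n=2$, by Balser \cite{Balser3} for $n=3$, and by Bolibrukh \cite{BolIrr} for irreducible systems. For reducible systems, sufficient conditions were given in \cite{BalserBol,BMM}, and systems of size four or five with two irreducible blocks were treated in \cite{BolSmall}. Upper bounds on the rank of a standard form can be found in \cite{GV}. To our knowledge, no counterexample was known, and the problem was open for every $n\geq4$.

\medskip

The purpose of this article is to decide the problem for all pairs $(n,r)$. Our construction shares its twisted setting with the work of Marchal and Alameddine \cite{MA} on the Painlev\'e $1$ hierarchy. They describe a polynomial $2\times2$ Lax matrix with a ramified, or twisted, pole by passing to its companion form. This creates apparent singularities, whose number is fixed by the pole and whose positions serve as coordinates. We go in the opposite direction, starting from a twisted companion form that has no apparent singularity in $\C^*$. In any polynomial form, the missing singularities must then sit at the origin, and this forces a large gap between the exponents there. We next attach one factor of rank one on each side of the twisted block. The two factors are tied by a logarithm at the origin and by another one at infinity, which bounds the gap by $r$. The two requirements are incompatible.

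\medskip

Two ideas are borrowed. The use of a single Jordan block to order the exponents at a Fuchsian point goes back to Bolibrukh's counterexamples to the Riemann--Hilbert problem \cite{BolRH}. The saturation of lattices in Proposition \ref{PropPair} is due to G\'erard and Levelt \cite{GL}. On the positive side, Lemma \ref{LemmaBol} is Bolibrukh's argument for irreducible systems, and Lemma \ref{LemmaGlue} is a criterion of the kind used in \cite{BalserBol,BolSmall}. We include their proofs since we need precise forms of them.

\medskip

Our results, in the order of the article, are the following. We write $\rho$ for the smallest degree of a standard form of a given system.
\begin{itemize}
\item Two explicit families of systems of Poincar\'e rank $r$ are introduced in Definition \ref{DefFamilies}. Their companion form is given in Proposition \ref{PropCompanion}.
\item The constraints imposed on a standard form by infinity and by the origin are obtained in Propositions \ref{PropInfinity} and \ref{PropOrigin}.
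\item A lower bound on $\rho$ is proved in Theorem \ref{TheoLower}. It gives systems with $\rho\geq r+\frac{r-3}{9}$ for $n=4$, and with $\rho\geq r+\frac{r(n-4)-1}{2(n-1)}$ for $n\geq5$.
\item The inequality $\rho\leq r$ is proved in all remaining cases in Theorem \ref{TheoPositive}. Thus \textbf{the reduction is always possible if and only if $n\leq3$ or $(n,r)\in\{(4,1),(4,2),(4,3),(5,1)\}$} (Theorem \ref{TheoMain}).
\item A counterexample of minimal size and a counterexample of Poincar\'e rank one are written out in Section \ref{SectionExamples}.
\end{itemize}

\section{Polynomial connections and lattices}

\subsection{The Birkhoff rank}

Two systems $\theta Y=AY$ and $\theta Y=PY$, meromorphic at infinity, are \emph{meromorphically equivalent} if
\begin{equation}\label{Gauge}
\theta T=PT-TA
\end{equation}
for some invertible matrix $T$ of meromorphic germs at infinity. Every system is meromorphically equivalent to one whose matrix is polynomial in $z$, if no condition is put on the degree \cite{Birkhoff,Turrittin}.

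\begin{definition}[Birkhoff rank]
The Birkhoff rank $\rho$ of a system is the smallest degree of a polynomial matrix in its meromorphic equivalence class.
\end{definition}

The reduction problem asks whether $\rho\leq r$ for all systems of Poincar\'e rank $r$. From now on an integer $r\geq1$ is fixed, and we set
\begin{equation}
B=z^{-r}\theta,\qquad \cR=\C[z,z^{-1}],\qquad \cO=\C[[z^{-1}]],\qquad \cF=\C((z^{-1})).
\end{equation}

\subsection{Lattices, degrees and orders}

A \emph{module} is a free $\cR$-module $M$ of finite rank with an action of $\theta$ satisfying the Leibniz rule. We write bases as columns, and the matrix of a basis $m$ is defined by $\theta m=Pm$. A polynomial system $\theta Y=AY$ defines a module with a basis $y_1,\dots,y_n$ of matrix $A$. We denote by $M^*$ the dual of $M$ and by $(y_i^*)$ the dual basis. We put
\[
M_0=\C((z))\otimes_{\cR} M,\qquad M_\infty=\cF\otimes_{\cR} M .
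\]
A \emph{lattice} $\Gamma\subset M_0$ is the $\C[[z]]$-span of a basis of $M_0$. A lattice $\Lambda\subset M_\infty$ is the $\cO$-span of a basis of $M_\infty$. For a vector $m$ and a covector $\zeta$ we define
\begin{equation}
\begin{aligned}
\ord m&=\max\{k : m\in z^k\Gamma\}, & \ord\zeta&=\max\{k:\zeta(\Gamma)\subset z^k\C[[z]]\},\\
\deg m&=\min\{k : m\in z^k\Lambda\}, & \deg\zeta&=\min\{k:\zeta(\Lambda)\subset z^k\cO\}.
\end{aligned}
\end{equation}
For scalars, $\ord$ and $\deg$ are the usual order at the origin and degree at infinity.

\begin{definition}[Admissible pair]
A pair of lattices $(\Gamma,\Lambda)$ is admissible if $\theta\Gamma\subset\Gamma$ and $B\Lambda\subset\Lambda$.
\end{definition}

If a polynomial system is equivalent to a system of Poincar\'e rank at most $r$, then its module has an admissible pair.

\begin{proposition}\label{PropPair}
Let $M$ be the module of a polynomial system of size $n$ and Birkhoff rank $\rho\geq r$. Assume that $M_\infty$ contains a $B$-stable lattice, and set $\tau=(n-1)(\rho-r)$. Then there is an admissible pair such that, for all nonzero $m\in M$ and $\zeta\in M^*$,
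\begin{equation}\label{DegOrd}
\deg m\geq\ord m-\tau,\qquad \deg\zeta\geq\ord\zeta .
\end{equation}
\end{proposition}

\begin{proof}
See Appendix \ref{AppPair}.
\end{proof}

\section{Twisted connections without apparent singularities}

\subsection{Two families of systems}

Set $D=\theta-z^r$. The systems below are block triangular, with diagonal blocks of sizes $1$, $b$ and $1$, so that $n=b+2$.

\begin{definition}\label{DefFamilies}
\emph{Family I.} Let $n=4$, $b=2$, and let $\sigma$ be an integer with $2\leq\sigma\leq r-2$. The system is
\begin{equation}\label{FamI}
\begin{aligned}
\theta y_1&=0, & Dy_2&=y_1+z^\sigma y_3,\\
Dy_3&=z^{r-\sigma}y_1+(1+z^{2r-1-\sigma})y_2,\qquad & \theta y_4&=y_1+z^{r-\sigma}y_2+y_3 .
\end{aligned}
\end{equation}
\emph{Family II.} Let $n\geq5$, $b=n-2$ and $\sigma=0$. The system is
\begin{equation}\label{FamII}
\begin{aligned}
\theta y_1&=0, & Dy_2&=y_1+z^{rb-1}y_{n-1},\\
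Dy_i&=y_{i-1}\quad(3\leq i\leq n-1),\qquad & \theta y_n&=y_1+y_{n-1}.
\end{aligned}
\end{equation}
\end{definition}

\begin{lemma}\label{LemmaRank}
Each of these systems is meromorphically equivalent to a system of Poincar\'e rank $r$, and to no system of lower rank.
\end{lemma}

\begin{proof}
In Family I, multiply $y_3$ by $z^{\sigma+1-r}$. In Family II, multiply $y_i$ by $z^{-r(n-1-i)}$ for $2\leq i\leq n-1$. All entries of the new matrix have degree at most $r$. The trace of the original matrix is $bz^r$, and a gauge transformation adds $\theta\log\det T$ to it, which is bounded at infinity.
\end{proof}

\subsection{Companion gauge}

Let $M$ be the module of one of these systems. We set $u=y_1$ and
\begin{equation}
\begin{array}{llll}
\text{I:}& e=y_2,& v=y_4-z^{-\sigma}y_2-\sigma^{-1}z^{-\sigma}y_1,& \cL=D^2-\sigma D-z^\sigma-z^{2r-1},\\[2pt]
\text{II:}& e=y_{n-1},& v=y_n,& \cL=D^b-z^{rb-1}.
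\end{array}
\end{equation}

\begin{proposition}\label{PropCompanion}
The vectors $u,e,De,\dots,D^{b-1}e,v$ form a basis of $M$, and
\begin{equation}\label{Companion}
\theta u=0,\qquad \cL e=c_1u,\qquad \theta v=u+c_2z^{-\sigma}e,
\end{equation}
with $(c_1,c_2)=(-\sigma,\sigma)$ in Family I and $(c_1,c_2)=(1,1)$ in Family II. Let $\xi$ and $\eta$ be the coordinates along $D^{b-1}e$ and $v$ in this basis. Then $\eta=y_n^*$, while $\xi=z^{-\sigma}y_3^*$ in Family I and $\xi=y_2^*$ in Family II.
\end{proposition}

\begin{proof}
In Family II we have $D^ie=y_{n-1-i}$ for $i<b$, and the claims are immediate. In Family I we have $De=y_1+z^\sigma y_3$, which gives the basis and the formulas for $\xi$ and $\eta$. Moreover,
\[
D^2e=-z^ru+\sigma z^\sigma y_3+z^\sigma Dy_3=\sigma(De-u)+(z^\sigma+z^{2r-1})e .
\]
Finally $\theta(z^{-\sigma}y_2)=-\sigma z^{-\sigma}e+z^{-\sigma}u+z^{r-\sigma}y_2+y_3$, which yields the formula for $\theta v$.
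\end{proof}

\begin{remark}\label{RemarkApparent}
The covector $\xi$ detects apparent singularities. As in \cite{MA}, take a polynomial $2\times2$ matrix $P$ of degree $r$, with a lower triangular Jordan block as leading coefficient and with $\deg P_{12}=r-1$. The companion form of $y_1$ has its apparent singularities at the $r-1$ zeros of $P_{12}$. The coordinate along $Dy_1$ is $y_2^*/P_{12}$, whose degree $1-r$ counts them. In the middle block of Family I, the entry $P_{12}$ is $z^\sigma$. Thus $\sigma$ apparent singularities have merged at the origin and the other $r-1-\sigma$ have escaped to infinity.
\end{remark}

\section{Local constraints on the lattices}

We keep the notation of Proposition \ref{PropCompanion}. The first proposition shows that the count of Remark \ref{RemarkApparent} holds for every stable lattice at infinity.

\begin{proposition}[Constraints at infinity]\label{PropInfinity}
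There exist $\hat e\in M_\infty$, $\hat\xi\in M_\infty^*$ and $\phi,\psi\in\cF$ with
\begin{equation}\label{Small}
e=\hat e+\phi u,\qquad \xi=\hat\xi+\psi\eta,\qquad \deg\phi\leq-rb,\qquad\deg\psi\leq-rb-\sigma,
\end{equation}
such that every $B$-stable lattice $\Lambda\subset M_\infty$ satisfies
\begin{align}
\deg u+\deg\eta&\leq r,\label{Link}\\
\deg\hat e+\deg\hat\xi&\leq1-r(b-1).\label{Count}
\end{align}
\end{proposition}

\begin{proof}
See Appendix \ref{AppInfinity}.
\end{proof}

The second proposition bounds the number of apparent singularities that the origin can absorb.

\begin{proposition}[Constraints at the origin]\label{PropOrigin}
Let $\Gamma\subset M_0$ be a $\theta$-stable lattice. Set $\nu_+=\ord u$, $\nu_-=-\ord\eta$ and $s=\nu_+-\nu_-$. Then
\begin{gather}
\ord e\geq\nu_-,\qquad \ord\xi\geq-\sigma-\nu_+,\label{Crude}\\
\ord e+\ord\xi\geq-\max(\sigma,s-\sigma).\label{Absorb}
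\end{gather}
\end{proposition}

\begin{proof}
See Appendix \ref{AppOrigin}.
\end{proof}

\section{Lower bound on the Birkhoff rank}

We may now compare the two points.

\begin{theorem}[Obstruction to the reduction]\label{TheoLower}
The Birkhoff rank of each system of Definition \ref{DefFamilies} satisfies
\begin{equation}\label{Bound}
(n-1)(\rho-r)\geq\min\left\{r(b-1)-1-\sigma,\ \frac{r(b-2)-1+\sigma}{2}\right\}.
\end{equation}
\end{theorem}

\begin{proof}
By Lemma \ref{LemmaRank}, Proposition \ref{PropPair} applies. Let $\tau=(n-1)(\rho-r)$ and let $(\Gamma,\Lambda)$ be the admissible pair it provides. If $\tau\geq r(b-1)$ there is nothing to prove, so we assume $\tau<r(b-1)$.

From \eqref{DegOrd} we have $\deg u\geq\nu_+-\tau$ and $\deg\eta\geq-\nu_-$. Together with \eqref{Link}, this gives
\begin{equation}\label{Spread}
s\leq r+\tau,\qquad \deg u\leq r+\nu_-,\qquad\deg\eta\leq r+\tau-\nu_+ .
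\end{equation}
Using \eqref{Small}, \eqref{Spread}, \eqref{Crude} and \eqref{DegOrd} in this order, we get
\begin{align*}
\deg(\phi u)&\leq\nu_--r(b-1)<\ord e-\tau\leq\deg e,\\
\deg(\psi\eta)&\leq-\sigma-\nu_++\tau-r(b-1)<\ord\xi\leq\deg\xi .
\end{align*}
Therefore $\deg\hat e=\deg e\geq\ord e-\tau$ and $\deg\hat\xi=\deg\xi\geq\ord\xi$. We add these two inequalities and apply \eqref{Count}, \eqref{Absorb} and \eqref{Spread}:
\[
r(b-1)-1\leq\tau+\max(\sigma,\,r+\tau-\sigma).
\]
Hence $\tau\geq r(b-1)-1-\sigma$ or $2\tau\geq r(b-2)-1+\sigma$.
\end{proof}

\begin{corollary}\label{CorNegative}
Every system of Family I has $\rho>r$. For $r\geq4$ and $\sigma=\lfloor2r/3\rfloor$ it has $\rho\geq r+\frac{r-3}{9}$. Every system of Family II has
\[
\rho\geq r+\frac{r(n-4)-1}{2(n-1)},
\]
so that $\rho>r$ whenever $r(n-4)\geq2$.
\end{corollary}

\begin{proof}
In Family I, the right-hand side of \eqref{Bound} is $\min\{r-1-\sigma,\frac{\sigma-1}{2}\}>0$. The value $\sigma=\lfloor2r/3\rfloor$ lies between $2$ and $r-2$, and it makes this minimum at least $\frac r3-1$. In Family II, the second term of the minimum is the smaller one.
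\end{proof}

\section{Reduction in the remaining cases}

\subsection{Types and exponents}

In this section all modules are assumed to have an admissible pair. This property passes to submodules and quotients. We use three classical facts, for which we refer to \cite{vdPS}.

\begin{enumerate}
\item[(F1)] (Birkhoff--Grothendieck.) For any pair $(\Gamma,\Lambda)$ in a module $V$ of rank $d$, there are a basis $m$ of $V$ and unique integers $k_1\geq\dots\geq k_d$ such that $(m_i)$ spans $\Gamma$ and $(z^{k_i}m_i)$ spans $\Lambda$. We call $(k_i)$ the \emph{type} of the pair. It is the splitting type of the vector bundle on $\mathbb P^1$ defined by the pair.
\item[(F2)] The space $V_0$ has a basis whose matrix is constant and lower triangular, with eigenvalues of real part in $[0,1)$.
\item[(F3)] (Levelt--Turrittin.) The differential module $V_\infty$ is the direct sum of its \emph{primary components}, in each of which all Jordan--H\"older constituents are isomorphic. A primary component with constituents of rank one has a basis of matrix $p(z)\,\mathrm{Id}+N$, with $p$ polynomial and $N$ constant nilpotent.
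\end{enumerate}

If $V$ is irreducible of rank $d>1$, then $V_\infty$ is not primary with constituents of rank one. Indeed, subtracting $p(z)$ from $\theta$ would give a module that is regular at $0$ and $\infty$. Such a module has a constant matrix and is therefore reducible.

For an admissible pair, the matrix $P$ of the basis in (F1) is polynomial and satisfies
\begin{equation}\label{DegP}
\deg P_{ij}\leq r-k_i+k_j .
\end{equation}
In particular $k_i-k_{i+1}\leq r$ if $V$ is irreducible. We call an admissible pair \emph{trivial} if its type is zero. A module with a trivial pair has Birkhoff rank at most $r$.

The \emph{exponents at the origin} $\alpha$ are the eigenvalues of $\theta$ on $\Gamma/z\Gamma$. To define the \emph{exponents at infinity} $\beta$, fix a Jordan--H\"older filtration of $V_\infty$. Each constituent $S$ inherits a lattice. Its exponent is the constant term of the trace of the matrix of a basis of this lattice, divided by $\operatorname{rk}S$. Passing to a sublattice of colength $l$ subtracts $l/\operatorname{rk}S$ from it. Let $\bar\alpha$ and $\bar\beta$ be the mean values, the second one being weighted by the ranks. Then
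\begin{equation}\label{Fuchs}
k_1+\dots+k_d=d\,(\bar\beta-\bar\alpha).
\end{equation}
Multiplying both lattices by $z$ preserves the type and adds $1$ to all exponents.

\subsection{Three lemmas}

\begin{lemma}[Gluing]\label{LemmaGlue}
Let $V_1,\dots,V_p$ be the successive quotients of a filtration of $M$ by submodules, with $V_1\subset M$. Assume that each $V_i$ has a trivial pair and that, for all $i<j$:
\begin{enumerate}
\item[$(0)$] no difference $\alpha^i-\alpha^j$ of exponents of $V_i$ and $V_j$ at the origin is a positive integer;
\item[$(\infty)$] $\re(\beta^j-\beta^i)<r+1$ for the exponents of isomorphic constituents of $V_{i,\infty}$ and $V_{j,\infty}$.
\end{enumerate}
Then $M$ has a trivial pair.
\end{lemma}

\begin{lemma}[Irreducible modules]\label{LemmaBol}
Let $V$ be irreducible. There is a constant $C$ such that every $B$-stable lattice $\Lambda$ belongs to a trivial pair whose exponents at the origin satisfy $|\alpha-\bar\beta|\leq C$.
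\end{lemma}

\begin{lemma}[Small ranks]\label{LemmaSmall}
Let $V$ be irreducible of rank $d$.
\begin{enumerate}
\item[(a)] Let $d=1$, or let $d=2$ with $r=1$ or $V_\infty$ reducible. Then $V$ has a trivial pair with $0\leq\re\alpha<1$ and $|\re(\beta-\bar\alpha)|\leq r/2$ for all exponents.
\item[(b)] Let $V_\infty$ be irreducible, with $d=2$ and $r\leq3$, or with $d=3$ and $r=1$. Then $V$ has a trivial pair with $|\re(\alpha-\alpha')|<r+1$ for any two exponents at the origin.
\item[(c)] Let $d=3$, $r=1$ and $V_\infty$ be reducible. Then $V$ has a trivial pair with $0\leq\re\alpha<1$ and $|\re(\beta-\bar\alpha)|\leq1$ for all exponents.
\end{enumerate}
\end{lemma}

\begin{proof}
The first two lemmas are proved in Appendix \ref{AppGlue} and the third one in Appendix \ref{AppSmall}.
\end{proof}

\subsection{Main theorem}

\begin{theorem}\label{TheoPositive}
Assume that $n\leq3$, or $n=4$ and $r\leq3$, or $n=5$ and $r=1$. Then every system of size $n$ and Poincar\'e rank at most $r$ has $\rho\leq r$.
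\end{theorem}

\begin{proof}
Let $M$ be the module of an equivalent polynomial system, and let $V_1,\dots,V_p$ be the quotients of a composition series of $M$. If $p=1$, we apply Lemma \ref{LemmaBol}. Otherwise we verify the hypotheses of Lemma \ref{LemmaGlue} in four situations. For an irreducible formal module $S$, let $f_i(S)$ be the rank of the $S$-primary component of $V_{i,\infty}$ divided by the rank of $V_i$.

\smallskip
\emph{Case 1: $p=2$ and $f_1\neq f_2$.} Choose $S$ with $f_1(S)<f_2(S)$. Take $B$-stable lattices $\Lambda^1,\Lambda^2$ that are sums of lattices in the primary components. Rescale $\Lambda^1$ so that all its exponents have larger real part than those of $\Lambda^2$. Now multiply the $S$-components of both lattices by $z^N$. Condition $(\infty)$ holds for every $N$, and $\re(\bar\beta^1-\bar\beta^2)\to-\infty$ as $N\to+\infty$. For large $N$, Lemma \ref{LemmaBol} provides trivial pairs satisfying $(0)$.

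\smallskip
\emph{Case 2: all factors are as in Lemma \ref{LemmaSmall}(a), or one is as in Lemma \ref{LemmaSmall}(c) and the others have rank one.} All exponents at the origin can be taken with real part in $[0,1)$, which gives $(0)$. In rank one we have $\beta=\alpha$. The bounds of the lemma then give $(\infty)$.

\smallskip
\emph{Case 3: one factor $V$ is as in Lemma \ref{LemmaSmall}(b) and the others have rank one.} For each class in $\C/\Z$, let $\alpha^-$ and $\alpha^+$ be the lowest and the highest exponent of $V$ at the origin in this class. If there is none, let $\alpha^-=\alpha^+$ be any representative. Then $\alpha^+-\alpha^-\leq r$. Give a factor of rank one in this class the exponent $\alpha^-$ if it precedes $V$, and $\alpha^+$ if it follows $V$. Condition $(0)$ is clear. Condition $(\infty)$ only involves factors of rank one in the same class, so it holds too.

\smallskip
\emph{Case 4: $p=2$ and both factors are as in Lemma \ref{LemmaSmall}(b) with $d=2$.} Multiply the pair of $V_2$ by a power of $z$ so that $\max\re\alpha^1-\min\re\alpha^2\in[0,1)$. This gives $(0)$. By \eqref{Fuchs}, $\beta^i=\bar\alpha^i$. The real part of $\bar\alpha^i$ is at distance less than $(r+1)/2$ from that of each exponent $\alpha^i$. Hence $\re(\beta^2-\beta^1)<r+1$.

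\smallskip
It remains to see that these cases are exhaustive. Let $p=2$ with unequal ranks. Since $n\leq5$, the ranks are coprime. If $f_1=f_2$, both $V_{i,\infty}$ would be primary with constituents of rank one, which is impossible for the larger factor. So we are in Case 1. Ranks $(1,1)$ belong to Case 2. Ranks $(2,2)$ belong to Case 2, 1 or 4 according as zero, one or two of the $V_{i,\infty}$ are irreducible.

Now let $p\geq3$. If all ranks are one, or if $r=1$ and all ranks are at most two, we are in Case 2. What is left is, up to order, $(2,1,1)$ with $r\leq3$ and $(3,1,1)$ with $r=1$. These belong to Case 2 or Case 3.
\end{proof}

Combining Lemma \ref{LemmaRank}, Corollary \ref{CorNegative} and Theorem \ref{TheoPositive}, we obtain the complete answer.

\begin{theorem}[Solution of Birkhoff's reduction problem]\label{TheoMain}
Let $n,r\geq1$. The following statements are equivalent.
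\begin{enumerate}
\item Every system of size $n$ and Poincar\'e rank $r$ is meromorphically equivalent to a system $\theta Y=P(z)Y$ with $P$ polynomial of degree at most $r$.
\item $n\leq3$ or $(n,r)\in\{(4,1),(4,2),(4,3),(5,1)\}$.
\end{enumerate}
\end{theorem}

\section{Examples}\label{SectionExamples}

\subsection{The smallest counterexample: $n=4$, $r=4$}

Take Family I with $r=4$ and $\sigma=2$, and multiply $y_3$ by $z^{-1}$. We obtain
\begin{equation}
z\frac{dY}{dz}=\begin{pmatrix}0&0&0&0\\ 1&z^4&z^3&0\\ z&z^4+z^{-1}&z^4-1&0\\ 1&z^2&z&0\end{pmatrix}Y .
\end{equation}
This system has Poincar\'e rank $4$, and only the term $z^{-1}$ prevents it from being in standard form. A standard form of degree $4$ would have to place $r-1=3$ apparent singularities at the origin. But $s\leq4$, so the origin absorbs at most $\max(2,s-2)=2$ of them. Since \eqref{FamI} is polynomial of degree $5$, the Birkhoff rank is exactly $5$.

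\subsection{A counterexample of Poincar\'e rank one: $n=6$, $r=1$}

Family II with $n=6$ and $r=1$ becomes, after the transformation of Lemma \ref{LemmaRank},
\begin{equation}
z\frac{dY}{dz}=\begin{pmatrix}0&0&0&0&0&0\\ z^{-3}&z-3&0&0&1&0\\ 0&z&z-2&0&0&0\\ 0&0&z&z-1&0&0\\ 0&0&0&z&z&0\\ 1&0&0&0&1&0\end{pmatrix}Y .
\end{equation}
It is not meromorphically equivalent to any system $\frac{dY}{dz}=\left(P_1+\frac{P_0}{z}\right)Y$ with constant $P_0,P_1$. Multiplying $y_1,y_2,y_3$ by $z^{-2}$ and $y_4$ by $z^{-1}$ in \eqref{FamII} gives a polynomial matrix of degree $2$. Hence $\rho=2$.

\section{Outlooks}

Theorem \ref{TheoMain} decides the reduction problem in terms of the size and the Poincar\'e rank. Two finer questions are not answered here.
\begin{itemize}
\item We do not know the largest Birkhoff rank for given $(n,r)$. Corollary \ref{CorNegative} shows that $\rho/r$ can exceed any number smaller than $3/2$. It would be interesting to know whether this ratio is bounded independently of $n$.
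\item All our counterexamples have a ramified pole. Cases 1 and 2 in the proof of Theorem \ref{TheoPositive} show that, for $n=4$, ramification is necessary for every $r$. For larger $n$, we leave open whether unramified systems can always be reduced.
\end{itemize}

\appendix

\section{Proof of Proposition \ref{PropPair}}\label{AppPair}

Let $A$ be the matrix of the system, and let $T$ satisfy \eqref{Gauge} with $P$ polynomial of degree $\rho$. Equation \eqref{Gauge} is a linear system for $T$ which is holomorphic on $\C^*$ and Fuchsian at the origin. Since $T$ is single-valued near infinity, it extends holomorphically to $\C^*$, with at most a pole at the origin. The same applies to $T^{-1}$. Thus $T\in GL_n(\cR)$, and $Ty$ is a basis of $M$ with matrix $P$.

Let $\Gamma$ and $\Lambda^{(0)}$ be the lattices spanned by this basis. The lattice $\Gamma$ is $\theta$-stable. Elements of $M$ and $M^*$ have Laurent polynomials as coordinates, so $\deg\geq\ord$ holds on them for the pair $(\Gamma,\Lambda^{(0)})$.

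Define $\Lambda^{(k+1)}=\Lambda^{(k)}+B\Lambda^{(k)}$. By the Leibniz rule these are $\cO$-modules, and $\Lambda^{(k)}\subset z^{k(\rho-r)}\Lambda^{(0)}$. They are all contained in $z^N\Lambda'$, where $\Lambda'$ is a $B$-stable lattice and $N$ is large, because $z^N\Lambda'$ is also $B$-stable. Their union $\Lambda$ is therefore a $B$-stable lattice.

The operator $B$ induces an endomorphism of the $n$-dimensional vector space $\Lambda/z^{-1}\Lambda$. The Cayley--Hamilton theorem gives $\Lambda=\Lambda^{(n-1)}+z^{-1}\Lambda$, and so $\Lambda=\Lambda^{(n-1)}$ by Nakayama's lemma. Hence $\Lambda^{(0)}\subset\Lambda\subset z^\tau\Lambda^{(0)}$. Replacing $\Lambda^{(0)}$ by $\Lambda$ lowers the degree of a vector by at most $\tau$, and does not lower the degree of a covector. This proves \eqref{DegOrd}.

\section{Proof of Proposition \ref{PropInfinity}}\label{AppInfinity}

\subsection{Formal splitting}

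On scalar series, $\cL f=(-1)^bz^{rb}f+(\text{terms of lower degree})$. Hence there is $\phi\in\cF$ with $\cL\phi=c_1$ and $\deg\phi=-rb$. By \eqref{Companion}, the vector $\hat e=e-\phi u$ satisfies $\cL\hat e=0$. Put $\hat e_i=D^i\hat e$ and let $K$ be the $\cF$-span of $\hat e_0,\dots,\hat e_{b-1}$. It is $\theta$-stable. Since $\hat e_i\equiv D^ie$ modulo $\cF u$, the covector $\eta$ vanishes on $K$ and $\xi$ restricts to the coordinate along $\hat e_{b-1}$.

We define a weight on $K$ by
\begin{equation}
\wt\Big(\sum_{i=0}^{b-1}f_i\hat e_i\Big)=\max_i\Big(\deg f_i+i\big(r-\tfrac1b\big)\Big).
\end{equation}
Each element of $\frac1b\Z$ is the weight of exactly one monomial $z^k\hat e_i$. We have $D(z^k\hat e_i)=z^k\hat e_{i+1}+kz^k\hat e_i$, and $\hat e_b=z^{rb-1}\hat e_0$ up to terms of lower weight. So $D$ raises the weight of every nonzero vector by exactly $r-\frac1b$. Consequently
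\begin{equation}
\pi=z^{-r}D=B-1
\end{equation}
lowers weights by exactly $\frac1b$. The operator $B=1+\pi$ is then bijective on $K$ and preserves weights.

Let $x\in K$ be the solution of $\theta x=c_2z^{-\sigma}\hat e$. It has weight $-\sigma-r$, so
\[
\deg\xi(x)\leq-\sigma-r-(b-1)\big(r-\tfrac1b\big)<-\sigma-rb+1 .
\]
The series $c_2z^{-\sigma}\phi$ has negative degree, so it equals $\theta\chi$ for some $\chi\in\cF$. By \eqref{Companion}, the vector $\hat v=v-x-\chi u$ satisfies $\theta\hat v=u$. We obtain a $\theta$-stable decomposition
\begin{equation}
M_\infty=K\oplus U,\qquad U=\cF u\oplus\cF\hat v .
\end{equation}
Let $\hat\xi$ be the covector equal to $\xi$ on $K$ and to zero on $U$, and let $\psi=\xi(\hat v)=-\xi(x)$. Since $\xi(u)=\eta(u)=0$ and $\eta(\hat v)=1$, we have $\xi=\hat\xi+\psi\eta$. This proves \eqref{Small}.

\subsection{Stable lattices}

Let $\Lambda$ be a $B$-stable lattice. It is closed for the $z^{-1}$-adic topology.

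We first show that $\Lambda=(\Lambda\cap K)\oplus(\Lambda\cap U)$. Choose polynomials $p_k(X)$ congruent to $1$ modulo $(X-1)^k$ and to $0$ modulo $X^k$. On $K$, the operator $p_k(B)-1$ lowers weights by at least $k/b$. On $U$, the operator $B$ lowers the degree relative to $\cO u+\cO\hat v$ by at least $r$, so $p_k(B)$ lowers it by at least $kr$. Thus, for $m\in\Lambda$, the sequence $p_k(B)m\in\Lambda$ converges to the component of $m$ in $K$. The claim follows.

Put $a=\deg u$ and $a'=\deg\eta$. The lattice $\Lambda\cap U$ has a basis formed by $z^{-a}u$ and a vector $m=z^{a'}(\hat v+hu)$ with $h\in\cF$. By stability,
\[
\theta m-a'm=z^{a'}(1+\theta h)u\in z^r\Lambda .
\]
The series $\theta h$ has no constant term, so $\deg(1+\theta h)\geq0$. Hence $a+a'\leq r$, which is \eqref{Link}.

Let $w\in\frac1b\Z$ be the largest weight in $\Lambda\cap K$, attained at a vector $m'$. The vectors $\pi^jm'\in\Lambda$ have weights $w-j/b$ for $j\geq0$. Every vector of weight at most $w$ is therefore a convergent $\C$-linear combination of them, and $\Lambda\cap K=\{\wt\leq w\}$. It follows that
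\[
\deg\hat e=\lceil-w\rceil\leq-w+1-\tfrac1b,\qquad \deg\hat\xi\leq w-(b-1)\big(r-\tfrac1b\big).
\]
The sum of these two degrees is an integer smaller than $2-r(b-1)$. This is \eqref{Count}.

\section{Proof of Proposition \ref{PropOrigin}}\label{AppOrigin}

Let $A=\sum_kA_kz^k$ be the matrix of the basis $y$. In both families, $N=A_0$ is strictly lower triangular with ones on the subdiagonal. There is a unique series $G=\mathrm{Id}+\sum_{k\geq1}G_kz^k$ such that the basis $\epsilon=Gy$ has matrix $N$. It is given by
\begin{equation}\label{Recursion}
(k-\operatorname{ad}N)G_k=-\sum_{j<k}G_jA_{k-j}.
\end{equation}
Let $\mathcal P$ be the set of matrices over $\C[[z]]$ whose first row and last column vanish off the diagonal. In Family I, we also require the entry $(2,3)$ to be divisible by $z^\sigma$. This set is an algebra, it is graded by the powers of $z$, and it contains $A$ and $N$. By \eqref{Recursion} it contains $G$, and hence $G^{-1}$.

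Let $W$ be the $\C$-span of the $\epsilon_i$. The operator $\theta$ acts on $z^kW$ with the single eigenvalue $k$ and a single Jordan block. A $\theta$-stable lattice $\Gamma$ contains $z^kW$ for all large $k$. By the decomposition into generalized eigenspaces, it is the closed sum of the spaces $\Gamma\cap z^kW$. Each of these is spanned by $z^k\epsilon_1,\dots,z^k\epsilon_j$ for some $j\geq0$. Hence
\begin{equation}
\Gamma=\bigoplus_{i=1}^n\C[[z]]\,z^{-\nu_i}\epsilon_i,\qquad\nu_1\geq\dots\geq\nu_n .
\end{equation}
For this lattice,
\[
\ord\sum_if_i\epsilon_i=\min_i(\ord f_i+\nu_i),\qquad\ord\zeta=\min_i(\ord\zeta(\epsilon_i)-\nu_i).
\]
The shape of $G$ gives $\nu_+=\nu_1$ and $\nu_-=\nu_n$. The vector $e$ is one of the $y_i$ and $z^\sigma\xi$ is one of the $y_i^*$, which gives \eqref{Crude}. In Family II, \eqref{Absorb} is the sum of the two inequalities in \eqref{Crude}.

In Family I, put $\delta=\nu_2-\nu_3$, so that $0\leq\delta\leq s$. The coordinates of $e=y_2$ in the basis $\epsilon$ form the second row of $G^{-1}$. The values of $z^\sigma\xi=y_3^*$ on this basis form the third column of $G$. Since both matrices belong to $\mathcal P$,
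\begin{align*}
\ord e&\geq\min(\nu_2,\nu_3+\sigma)=\nu_3+\min(\delta,\sigma),\\
\sigma+\ord\xi&\geq\min(\sigma-\nu_2,-\nu_3)=-\nu_2+\min(\delta,\sigma).
\end{align*}
Thus $\ord e+\ord\xi\geq-|\delta-\sigma|\geq-\max(\sigma,s-\sigma)$.

\section{Proofs of Lemmas \ref{LemmaGlue} and \ref{LemmaBol}}\label{AppGlue}

\subsection{Proof of Lemma \ref{LemmaGlue}}

Lift to $M$ the bases $m^j$ of the trivial pairs. Then $\theta m^j=P_jm^j+\sum_{i<j}C_{ji}m^i$, where $P_j$ is polynomial of degree at most $r$ and $C_{ji}$ has entries in $\cR$. Replacing $m^j$ by $m^j+Xm^i$ adds $\theta X+XP_i-P_jX$ to $C_{ji}$. The other blocks that change are farther from the diagonal. By induction on $j-i$, it suffices to show that every matrix over $\cR$ is the sum of such an expression and of a polynomial of degree at most $r$.

If this fails, some nonzero linear form vanishes on both kinds of matrices. It maps a matrix $C$ to the constant term of $\Tr(ZC)$, for a two-sided formal series $Z=\sum_{k\in\Z}Z_kz^k$. The vanishing conditions read
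\[
Z_k=0\ \text{ for }-r\leq k\leq0,\qquad \theta Z=P_iZ-ZP_j .
\]
Write $Z=Z_++Z_-$ with $Z_+=O(z)$ and $Z_-=O(z^{-r-1})$. In the differential equation, $Z_+$ contributes only positive powers of $z$ and $Z_-$ only negative powers. So each of them is a solution.

If $Z_+\neq0$, its lowest term satisfies $kZ_k=P_i(0)Z_k-Z_kP_j(0)$ with $k\geq1$. This contradicts $(0)$.

If $Z_-\neq0$, then $m^i\mapsto Z_-m^j$ is a nonzero horizontal map $V_{i,\infty}\to V_{j,\infty}$ sending $\Lambda^i$ into $z^{-r-1}\Lambda^j$. Take the first step of the Jordan--H\"older filtration of $V_{i,\infty}$ that is not killed, and the first step in $V_{j,\infty}$ that contains its image. We get an isomorphism between two constituents, with the same inclusion of lattices. Their exponents satisfy $\re\beta^i\leq\re\beta^j-r-1$. This contradicts $(\infty)$.

\subsection{Proof of Lemma \ref{LemmaBol}}

Let $d$ be the rank of $V$ and let $\epsilon$ be a basis as in (F2). For a non-increasing $\nu\in\Z^d$, the lattice $\Gamma_\nu$ spanned by the $z^{-\nu_i}\epsilon_i$ is $\theta$-stable. Take $\nu_i=-idr$, and let $k$ and $m$ be the type and the basis of $(\Gamma_\nu,\Lambda)$ given by (F1). By irreducibility, $k_1-k_d\leq(d-1)r$.

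Order the vectors $z^{-\nu_i}\epsilon_i$ into a column $\epsilon'=gm$, with $g\in GL_d(\C[[z]])$, in such a way that the lower right principal minors of $g(0)$ are nonzero. Then $g=g_+g_-$ over $\C[[z]]$, with $g_+$ upper triangular and $g_-$ lower unipotent. Write $z^k=\operatorname{diag}(z^{k_i})$. Since $z^kg_+z^{-k}\in GL_d(\C[[z]])$, the lattice $\Gamma$ spanned by $z^k\epsilon'$ is also spanned by $(z^kg_-z^{-k})\,z^km$. The matrix in parentheses is lower unipotent, and $z^km$ spans $\Lambda$. The bundle of $(\Gamma,\Lambda)$ is thus an iterated extension of trivial line bundles, so its type is zero.

Now $\Gamma=\Gamma_{\nu-k'}$ for a permutation $k'$ of $k$, and $\nu-k'$ is still decreasing. So the pair is admissible. The differences between its exponents at the origin are bounded independently of $\Lambda$, and their mean is $\bar\beta$ by \eqref{Fuchs}.

\section{Proof of Lemma \ref{LemmaSmall}}\label{AppSmall}

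\subsection{Elementary modifications}

Let $(\Gamma,\Lambda)$ be admissible. Take a line in $\Gamma/z\Gamma$ invariant under $\theta$, or a line in $\Lambda/z^{-1}\Lambda$ invariant under $B$, and let $m$ lift a generator of it. Adding $z^{-1}m$ to $\Gamma$, respectively $zm$ to $\Lambda$, gives a new admissible pair. We call this \emph{raising} along the line. It increases $\sum k_i$ by one. At the origin, it subtracts $1$ from one exponent. Dually, \emph{lowering} replaces a lattice by the preimage of an invariant hyperplane, and decreases $\sum k_i$ by one.

In all cases we start with the lattice $\Gamma$ given by (F2), so that $0\leq\re\alpha<1$. We choose $\Lambda$ with $\sum k_i=0$, which is possible by raising or lowering at infinity. Rank one needs nothing more.

\subsection{Rank two}

Let $\kappa=k_1-k_2\leq r$ be the \emph{gap}. It is initially even. When $\kappa>0$, we call the subbundle generated by $m_1$ the \emph{top line}. Raising along its fibre increases the gap by one, and raising along any other line decreases the gap by one. The top line is unchanged as long as the gap stays positive. When the gap is zero, a rescaling of $\Lambda$ makes the pair trivial.

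By \eqref{DegP}, the polynomial $R=P_{12}$, whose zeros are the apparent singularities, has degree at most $r-\kappa$. It is nonzero by irreducibility. The top line is invariant at the origin if and only if $R(0)=0$. It is invariant at infinity if and only if $\deg R<r-\kappa$.

\smallskip
\emph{Proof of (a).} If $V_\infty$ is irreducible and $r=1$, then $\kappa=0$ and $\beta=\bar\alpha$. If $V_\infty$ is reducible, it is a sum of two lines by (F3). We take $\Lambda$ split, with $|\re(\beta_1-\beta_2)|\leq1$. At each step, one of the two summands differs from the top line at infinity. So $\kappa$ raisings close the gap, and they leave $|\re(\beta_1-\beta_2)|\leq\kappa+1$.

If $\kappa=r$, the top line is not invariant at infinity. The first raising may then be done on the summand with the smaller $\re\beta$, and the bound improves to $\kappa$. In all cases $|\re(\beta_1-\beta_2)|\leq r$, and $\bar\beta=\bar\alpha$ after rescaling. This proves (a).

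\smallskip
\emph{Proof of (b) for $d=2$.} We may assume $\kappa=2$, so that $r\in\{2,3\}$. The first vector $\epsilon_1$ of the basis (F2) is an eigenvector of $\theta$, and we may raise repeatedly along it. If it is transverse to the top line before a raising, it remains so afterwards.

If $R(0)\neq0$, two such raisings close the gap. If $R(0)=0$, then $r=3$ and $\deg R=1$. The top line is then not invariant at infinity, so one raising at infinity decreases the gap. We keep this raising for the end. A first raising along $\epsilon_1$ gives gap $1$ or $3$. In the second case the new $R$ is a nonzero constant, and two more raisings along $\epsilon_1$ give gap $1$. Altogether we have raised at most $r$ times at the origin, so $|\re(\alpha_1-\alpha_2)|<r+1$.

\subsection{Rank three with $r=1$}

The type is $(0,0,0)$ or $(1,0,-1)$. In the second case, \eqref{DegP} and irreducibility show that $P_{13}=0$ and that $P_{12}$ and $P_{23}$ are nonzero constants. So the top line is cyclic in the fibres at $0$ and at $\infty$. No invariant line lies in the subbundle generated by $m_1$ and $m_2$, and no invariant plane contains the top line.

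Any raising therefore gives type $(1,0,0)$, with the same top line. A subsequent lowering along a plane that does not contain the top line gives type $(0,0,0)$.

\smallskip
\emph{Proof of (b) for $d=3$.} If the pair is not trivial, we raise once at the origin and lower once at infinity. The exponents at the origin then have real parts in $[-1,1)$.

\smallskip
\emph{Proof of (c).} Here $V_\infty$ has at least two primary components. Each one is irreducible, or has rank two and a basis of matrix $p\,\mathrm{Id}+N$. Choose stable lattices in the constituents, with $\sum k_i=0$ and with the real parts of the exponents at distance at most $1$ from each other. This is achieved by repeatedly lowering a largest exponent and raising a smallest one.

In a reducible component, take a lattice spanned by multiples of the two basis vectors by powers of $z$, giving the larger exponent to a vector that spans a submodule. This lattice is stable, and $B$ acts on its fibre as a scalar. Let $\Lambda$ be the direct sum of the lattices so obtained. Then $|\re(\beta-\bar\alpha)|\leq1$, and we are done if the type is zero.

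If the type is $(1,0,-1)$, then $B$ has a cyclic vector in the fibre, so all components are irreducible. We raise in a component with the smallest $\re\beta$, and we lower in another component with the largest $\re\beta$. The linear form that defines the lowering is an eigenvector of the transpose of $B$. It is thus nonzero on the top line, and it is not affected by the raising. The resulting pair is trivial. An exponent with $\re\beta\leq\re\bar\alpha$ has increased by at most $1$, and one with $\re\beta\geq\re\bar\alpha$ has decreased by at most $1$. Hence $|\re(\beta-\bar\alpha)|\leq1$ still holds.

\end{document}
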